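\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{prop1}{Proposition}
\newtheorem*{thm1}{Theorem}
\newtheorem*{cor1}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\trdeg}{\operatorname{tr.deg}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}

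\begin{document}

\title{On arithmeticity of non-$\omega$-categorical differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an arithmeticity theorem for algebraic differential equations of arbitrary order. Let $p$ be a geometrically trivial minimal type in $\mathrm{DCF}_0$ whose Galois groupoid is finite dimensional. We show that $p$ fails to be $\omega$-categorical if and only if it is interalgebraic with an equation satisfied by the uniformizing map of a Shimura variety along a curve. In particular, a Schwarzian equation with no Liouvillian solution is non-$\omega$-categorical exactly when it is pulled back from an arithmetic Fuchsian group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Once a differential equation is known to define new transcendental functions in the sense of Painlev\'e, one wants to know how these functions are related to each other. Model theory has turned this into a classification problem. By the trichotomy theorem of Hrushovski-Sokolovi\'c \cite{HS}, a strongly minimal equation is nonorthogonal to the constants, nonorthogonal to a Manin kernel, or geometrically trivial. In the first two cases an algebraic group accounts for the relations between solutions. In the third, the theorem says only that all relations come from pairs of solutions.

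Lascar asked whether a geometrically trivial equation must be $\omega$-categorical, so that each solution is algebraically related to only finitely many others. Hrushovski proved this in order one (see \cite{HI,FM}). It was then established for the first Painlev\'e equation by Nishioka \cite{Nis}, and for the other Painlev\'e equations with generic parameters by Nagloo-Pillay \cite{NP}. Recently Eagles-Nagloo \cite{EN} proved it for $P_{II}(\alpha)$ at every value of $\alpha$, and determined all the relations.

The general answer is nevertheless negative. Freitag-Scanlon \cite{FS} showed that the equation of the $j$-function is strongly minimal and geometrically trivial, while the modular polynomials relate each solution to infinitely many others. This equation belongs to the family
\begin{equation}\label{schwarzian}
S(y)+R(y)y'^2=0,\qquad S(y)=\frac{y'''}{y'}-\frac32\Big(\frac{y''}{y'}\Big)^2,
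\end{equation}
and Casale, Freitag and Nagloo explained the example as follows.

\begin{prop1}[Casale-Freitag-Nagloo \cite{CFN}]
Let $\Gamma$ be a Fuchsian group of the first kind and of genus zero. The equation \eqref{schwarzian} satisfied by its uniformizer is strongly minimal and geometrically trivial. It is $\omega$-categorical if and only if $\Gamma$ is not arithmetic.
\end{prop1}

They asked whether arithmetic groups are the only source of non-$\omega$-categorical trivial equations. Uniformizing maps of higher dimensional Shimura varieties satisfy similar equations \cite{Sca,MPT,BCFN2}, and the question should be read as including these.

The proof of the proposition starts from a lattice and applies Margulis' theorem on commensurators \cite{Mar}. A general equation provides no lattice. Already for \eqref{schwarzian}, the monodromy need not be discrete and the singularities need not be regular. Triangle equations with generic parameters were treated in \cite{BCFN1}, but to our knowledge the question has remained open for arbitrary $R$.

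In this paper we answer it for all equations, of any order, whose Galois groupoid in the sense of Malgrange \cite{Mal} is finite dimensional (Definition \ref{groupoid}). This class contains the Schwarzian equations and, more generally, all transitive Lie systems, such as those of Ramanujan and Darboux-Halphen. The equations that appear in the answer are those of the functions $\pi(h\tau(t))$. Here $\pi$ is the uniformizing map of a Shimura variety with group $H$, $\tau$ is a fixed curve, and $h$ varies in $H(\C)$. We call their generic types \emph{Shimura types} (Definition \ref{shimura}).

\begin{thm1}
Let $p$ be a geometrically trivial minimal type whose Galois groupoid is finite dimensional. Then $p$ is not $\omega$-categorical if and only if, over a larger base field, it is interalgebraic with a Shimura type.
\end{thm1}

\begin{cor1}
Let $R\in\C(y)$, and suppose that $\frac{du}{dy}+u^2+\frac12R=0$ has no algebraic solution. Then \eqref{schwarzian} is not $\omega$-categorical if and only if it is the pullback, by an algebraic function, of the equation of an arithmetic Fuchsian group.
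\end{cor1}

Let us describe the proof. The relations between solutions form a group $\GG$ acting on an algebraically closed function field. If $p$ is trivial and not $\omega$-categorical, we show that $\GG$ preserves no nonzero finite dimensional space of closed $1$-forms. Harmonic maps attach such forms canonically to any connection preserved by $\GG$, so these forms vanish. This forces the connection to be regular, rigid and integral, and produces a variation of Hodge structure. Its period image is homogeneous, and is therefore a Shimura variety. Only at the last step do we use the Galois groupoid, whose Lie algebra supplies the connection.

The use of $1$-forms to bound correspondences goes back to Hrushovski-Itai \cite{HI} in order one. The passage from harmonic maps to integral variations follows Simpson \cite{Sim} and Corlette-Simpson \cite{CS}. The homogeneity argument is modelled on Gromov's open-dense theorem \cite{Gro}. The closest geometric precedent is S.~Mochizuki's characterization of Shimura curves by \'etale correspondences \cite{SMoc} (see also \cite{Kri}). Our correspondences may be ramified and act in any dimension.

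We do not settle the question when the Galois groupoid is infinite dimensional, as it is for the Painlev\'e equations with very general parameters \cite{CD}. There we prove only that a counterexample can preserve no nontrivial flat connection (Theorem \ref{core}).

The paper is organized as follows. Section 2 collects the definitions and the results we quote. Section 3 derives the consequences of triviality for $\GG$. Section 4 studies invariant connections and Section 5 their period maps. Section 6 proves the theorem and the corollary.

\section{Preliminaries}

We work in a saturated model $(\U,\partial)$ of $\mathrm{DCF}_0$ of cardinality larger than the continuum, and write $a'=\partial a$. Base fields $K,L$ are algebraically closed differential subfields of cardinality at most the continuum.

\subsection{Trivial minimal types}
Let $p=\tp(a/K)$ have finite order $n=\trdeg_KK\gen a>0$.

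\begin{defn}
The type $p$ is \emph{minimal} if, for every $L\supseteq K$, each realization of $p$ has order $0$ or $n$ over $L$. A minimal type is \emph{geometrically trivial} if, over every such $L$, pairwise independent realizations are independent. A trivial minimal type is \emph{$\omega$-categorical} if $K\gen a^{alg}$ contains only finitely many of its realizations.
\end{defn}

The following is standard; see \cite{Pil} for (1) and (2), and \cite{HS,Marker} for (3).

\begin{fact}\label{trivial}
Let $p=\tp(a/K)$ be minimal and geometrically trivial.
\begin{enumerate}
\item A tuple from $K\gen a^{alg}$ that is not contained in $K$ is interalgebraic with $a$, and its type is minimal and geometrically trivial.
\item If $b_1,b_2$ realize $p$, are not algebraic over $L\supseteq K$, and $b_2\in L\gen{b_1}^{alg}$, then $b_2\in K\gen{b_1}^{alg}$.
\item Let $A$ be $\mathbb G_m$ or a simple abelian variety over $K$. There is a $K$-definable homomorphism $\mu:A(\U)\to\U^r$, the logarithmic derivative or the Manin map, such that no point of its kernel has a trivial minimal type over $K$.
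\end{enumerate}
\end{fact}

By (2), passing to a nonforking extension does not affect $\omega$-categoricity. From now on $p$ is minimal and geometrically trivial, and we set
\[
E=K\gen a^{alg},\qquad T=\Der(E/K),\qquad \GG=\{g\in\operatorname{Aut}(E/K):g\partial=\partial g\}.
\]
Triviality implies that $E$ and $K$ have the same constants. Let $b$ be a tuple as in (1). The orbit $\GG b$ is the set of realizations of $\tp(b/K)$ in $E$, and the stabilizer of $b$ has finite orbits on $E$. Hence
\begin{equation}\label{orbit}
p\text{ is $\omega$-categorical}\iff \GG b\text{ is finite}.
\end{equation}

\subsection{The Galois groupoid}
Let $x_1,\dots,x_n$ be a transcendence basis of $E$ over $K$. Adjoin to $E$ indeterminates $x_i^\alpha$, for $0\neq\alpha\in\mathbb N^n$. The resulting field $\E$ has commuting $K$-derivations $D_1,\dots,D_n$ with $D^\alpha x_i=x_i^\alpha$. It is the function field of the bundle of formal frames, and does not depend on the chosen basis. The derivation $\partial$, the elements of $T$ and the elements of $\GG$ extend uniquely to $\E$ so as to commute with the $D_s$. The field $\I=\{f\in\E:\partial f=0\}$ is the field of differential invariants that defines Malgrange's groupoid \cite{Mal,CD}.

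\begin{defn}\label{groupoid}
The \emph{dimension of the Galois groupoid} of $p$ is $\trdeg_{K\I}\E$.
\end{defn}

Enlarging $K$ cannot increase this dimension. We therefore assume from now on that \emph{$K$ is differentially closed and has the cardinality of the continuum}.

Let $e$ be the matrix $(D_sx_i)$. If $\xi\in T$ commutes with $\partial$, then $\xi(x)$ and the columns of $e$ satisfy the same linear differential equation. So the vector
\begin{equation}\label{cxi}
c_\xi=e^{-1}\xi(x)
\end{equation}
has entries in $\I$.

\begin{lemma}\label{lie}
If $T$ is spanned over $E$ by derivations commuting with $\partial$, then the Galois groupoid has dimension at most $n$.
\end{lemma}
\begin{proof}
By \eqref{cxi} the entries of $e$ lie in $E\I$. This field is then stable under the $D_s$, and so equals $\E$.
\end{proof}

The lemma applies to any transitive Lie system $x'=\sum\kappa_iV_i(x)$. Here $\kappa_i\in K$, and the $V_i$ are rational vector fields over the constants that span a finite dimensional Lie algebra and generically span the tangent space. Indeed, $[\partial,\cdot\,]$ preserves the $K$-span of the $V_i$, which therefore has a basis commuting with $\partial$.

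\subsection{Shimura types}
Let $H$ be a $\Q$-simple adjoint group such that the symmetric space $\mathcal D$ of $H(\R)^+$ is a Hermitian domain of positive dimension. Let $\check{\mathcal D}$ be the compact dual. For a neat congruence subgroup $\Gamma$ of $H(\Q)^+=H(\Q)\cap H(\R)^+$, let $\pi:\mathcal D\to M=\Gamma\backslash\mathcal D$ be the quotient map. The variety $M$, its Hecke correspondences, the flat $H$-bundle $\Gamma\backslash(\mathcal D\times H(\C))$ and the natural map from this bundle to $\check{\mathcal D}$ are algebraic and defined over $\Q^{alg}$ \cite{Mil}.

Write $J_k$ for $k$-jets of parametrized curves. An $H$-orbit $O\subseteq J_k(\check{\mathcal D})$ determines the subvariety $Q_O\subseteq J_k(M)$ of jets whose lifts under $\pi$ lie in $O$. By the previous paragraph this makes sense for orbits defined over $K$. The variety $Q_O$ has the same dimension as $O$. It is irreducible, since it fibers over $M$ with fiber an orbit of a parabolic subgroup. For $m\in M(\U)$, write $j_k(m)=(m,m',\dots,m^{(k)})\in J_k(M)(\U)$.

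\begin{defn}\label{shimura}
The type $\t p(m/K)$ is a \emph{Shimura type} if, for every $k$, there is an orbit $O_k$ defined over $K$ such that $j_k(m)$ is a generic point of $Q_{O_k}$ over $K$.
\end{defn}

Suppose that $M$ is a curve and $x$ is a nonconstant function on it. Let $R_\Gamma(x)$ be the Schwarzian derivative of $\pi^{-1}$ with respect to $x$. The orbits of immersed $3$-jets in $\mathbb P^1$ are the level sets of $S$. So the nonconstant Shimura types on $M$ are the generic types of the equations
\begin{equation}\label{curve}
S(x)+R_\Gamma(x)x'^2=\kappa,\qquad\kappa\in K.
\end{equation}

\begin{lemma}\label{converse}
If $p$ is interalgebraic with a Shimura type, then $p$ is not $\omega$-categorical.
\end{lemma}
\begin{proof}
Hecke correspondences are \'etale, are defined over the constants, and preserve each $Q_O$. So every Hecke translate of $m$ has generic jets in the same varieties $Q_{O_k}$, and has the same type as $m$. There are infinitely many such translates. Now apply \eqref{orbit}.
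\end{proof}

\subsection{Harmonic maps}
Let $U$ be a smooth irreducible quasi-projective complex variety. By a \emph{connection} we mean an algebraic vector bundle on $U$ with a flat algebraic connection, possibly irregular at infinity.

We use T.~Mochizuki's extension of the Corlette-Simpson correspondence. See \cite[Chapter 16]{Moc11} for (1), \cite{Moc07} for (2), and \cite[Section 4]{Sim} for the argument giving (3).

\begin{fact}\label{harmonic}
Let $V$ be a semisimple connection on $U$.
\begin{enumerate}
\item $V$ has a canonical pluriharmonic metric, namely the one that is $\sqrt{-1}\,\R$-good wild on a suitable compactification. It is unique up to automorphisms of $V$ and is compatible with generically finite dominant pullback. The characteristic polynomial of its Higgs field $\theta$ is algebraic. If $\theta$ is nilpotent, then $V$ has regular singularities.
\item For regular $V$, the canonical metric is the tame purely imaginary one. Conversely, every tame purely imaginary harmonic bundle has semisimple monodromy. A harmonic bundle with nilpotent Higgs field is tame and purely imaginary.
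\item If replacing $\theta$ by $s\theta$ gives an isomorphic harmonic bundle whenever $|s|=1$, then $V$ underlies a polarized complex variation of Hodge structure.
\end{enumerate}
\end{fact}

The eigenvalues of $\theta$ are closed $1$-forms. To see this, let $\Pi$ be a local holomorphic projector onto a generalized eigenbundle, and let $\partial_h$ be the $(1,0)$ part of the Chern connection. Then $\partial_h\theta=0$, the form $\theta$ is block diagonal for $\Pi$, and $\partial_h\Pi$ is block off-diagonal. Hence $\tr(\theta\Pi)$ is closed.

The nonarchimedean counterpart originates with Gromov-Schoen \cite{GS}. For the quasi-projective case see \cite{BDDM,DM}, and also \cite{BBT}.

\begin{fact}\label{building}
Let $F$ be a finite extension of $\Q_\ell$ and let $\rho:\pi_1(U)\to\GL_r(F)$ be semisimple. An equivariant pluriharmonic map of logarithmic energy growth to the extended Bruhat-Tits building determines a multivalued algebraic $1$-form on $U$ with closed branches. This form depends only on the isomorphism class of $\rho$ and is compatible with generically finite dominant pullback. It vanishes if and only if $\rho$ has bounded image.
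\end{fact}

\section{The group of relations}

Throughout Sections 3--5 we assume that \emph{$p$ is not $\omega$-categorical}, and $G$ denotes a subgroup of finite index in $\GG$. By \eqref{orbit}, every element of $E\setminus K$ has an infinite $G$-orbit. Triviality gives much more.

\begin{lemma}\label{functions}
Every finite dimensional $G$-stable $K$-subspace of $E$ is contained in $K$.
\end{lemma}
\begin{proof}
Suppose not, and let $w=(w_1,\dots,w_r)$ be a basis of a counterexample. We have $g(w)=A_gw$ with $A_g\in\GL_r(K)$, and infinitely many matrices $A_g$ occur. Each preserves the Kolchin locus $Y$ of $w$ over $K$. So the stabilizer of $Y$ in $\GL_r(\U)$ is an infinite $K$-definable group. Choose an element $A\notin\GL_r(K)$ of this group that is independent from $w$ over $K$, and put $L=K\gen A^{alg}$.

Both $w$ and $Aw$ are generic points of $Y$ over $L$. By Fact \ref{trivial}(2), the entries of $Aw$ lie in $E$. Choose an entry $A_{ij}\notin K$ and a $K$-linear map $\ell:L\to K$ with $\ell(1)=0$ and $\ell(A_{ij})\neq0$. The fields $L$ and $E$ are linearly disjoint over $K$, so $\ell$ extends $E$-linearly to the ring they generate. Applying it to $\sum_kA_{ik}w_k\in E$ gives $\sum_k\ell(A_{ik})w_k=0$. This contradicts the linear independence of the $w_k$.
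\end{proof}

\begin{lemma}\label{points}
Let $A$ be $\mathbb G_m$ or a simple abelian variety over $K$. If the $G$-orbit of $b\in A(E)$ spans a finite dimensional $\Q$-subspace of $A(E)/A(K)$, then $b\in A(K)$.
\end{lemma}
\begin{proof}
Let $\mu$ be as in Fact \ref{trivial}(3). The coordinates of the points $\mu(gb)=g\mu(b)$, together with $1$, span a finite dimensional $G$-stable $K$-subspace of $E$. So $\mu(b)\in K^r$ by Lemma \ref{functions}. Since $K$ is differentially closed, $\mu(b)=\mu(c)$ for some $c\in A(K)$. Parts (1) and (3) of Fact \ref{trivial} now give $b-c\in A(K)$.
\end{proof}

To use transcendental methods, fix an isomorphism of abstract fields $K\cong\C$ over $\Q^{alg}$. It does not respect the derivation. It allows us to regard $K$-varieties as complex varieties, and $\GG$ then acts $\C$-linearly on $E$.

A \emph{model} is a smooth quasi-projective $K$-variety $U$ whose function field is a subfield of $E$ with algebraic closure $E$. To \emph{refine} $U$ is to replace it by a model that maps to it. Put
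\[
H^1(E,\Q)=\varinjlim_U H^1(U,\Q).
\]
The transition maps are injective morphisms of mixed Hodge structures, and $\GG$ acts on the limit preserving this structure. By the algebraic de Rham theorem, $H^1(E,\C)$ is the space of closed forms in $\Omega^1_{E/K}$ modulo $dE$.

\begin{prop}\label{forms}
Neither $H^1(E,\C)$ nor the space of closed forms in $\Omega^1_{E/K}$ has a nonzero finite dimensional $G$-stable subspace.
\end{prop}
\begin{proof}
Suppose that $H^1(E,\C)$ has one. Let $W$ be the smallest rational mixed Hodge substructure whose complexification contains it. Then $W$ is nonzero, finite dimensional and $G$-stable. A simple substructure of $W$ is isomorphic to $H^1(A,\Q)$, where $A$ is $\mathbb G_m$ or a simple abelian variety.

The quasi-Albanese map of a model induces an isomorphism on $H^1$. Together with \cite[Section 10.1]{Del74}, this shows that $b\mapsto b^*$ is a $G$-equivariant isomorphism
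\[
A(E)/A(K)\longrightarrow\operatorname{Hom}_{\mathrm{MHS}}\big(H^1(A,\Q),H^1(E,\Q)\big).
\]
The morphisms with image in $W$ form a nonzero finite dimensional $G$-stable subspace, contradicting Lemma \ref{points}.

It follows that a finite dimensional $G$-stable space of closed forms consists of exact forms. Their primitives form a finite dimensional $G$-stable subspace of $E$. By Lemma \ref{functions} the forms vanish.
\end{proof}

\section{Invariant connections}

Let $U$ be a model and $g\in\GG$. A \emph{graph} of $g$ is a model $Z$ with two morphisms $p_1,p_2:Z\to U$ such that $p_1^*f=f$ and $p_2^*f=g(f)$ for all $f\in K(U)$. Both are dominant and generically finite. In particular, they preserve semisimplicity of connections and of local systems.

\begin{defn}
A connection or local system $V$ on $U$ is \emph{$G$-invariant} if every $g\in G$ has a graph on which $p_1^*V\cong p_2^*V$. It is \emph{trivial over $E$} if it becomes trivial after refining $U$.
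\end{defn}

Invariance is unaffected by refining $U$. After a refinement, the irreducible constituents of $V$ stay irreducible on all finer models. If $V$ is $G$-invariant, $G$ permutes their classes over $E$, so each is invariant under a subgroup of finite index.

\begin{lemma}\label{regular}
A $G$-invariant semisimple connection has nilpotent Higgs field and regular singularities.
\end{lemma}
\begin{proof}
By Fact \ref{harmonic}(1), the eigenvalues of the Higgs field form a finite $G$-stable set of closed forms in $\Omega^1_{E/K}$. They vanish by Proposition \ref{forms}.
\end{proof}

\begin{prop}\label{rigid}
Let $V$ be a $G$-invariant semisimple complex local system on $U$. Then the traces of its monodromy are algebraic integers, and $V$ underlies a polarized complex variation of Hodge structure.
\end{prop}
\begin{proof}
For each $g\in G$ fix a graph $Z_g$ on which the two pullbacks of $V$ are isomorphic. In the character variety of $\pi_1(U)$ containing $V$, let $\mathcal M$ be the set of characters whose two pullbacks agree on every $Z_g$. This is an affine variety defined over $\Q$. Its points correspond to $G$-invariant semisimple representations.

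Suppose that some $\rho\in\mathcal M(\Q^{alg})$ has a trace that is not an algebraic integer. Then $\rho$ is unbounded over a finite extension of some $\Q_\ell$. Fact \ref{building} gives a finite $G$-stable set of closed forms, not all zero. This contradicts Proposition \ref{forms}. So all traces take integral values on $\mathcal M(\Q^{alg})$. A nonconstant function on an irreducible variety over $\Q^{alg}$ omits only finitely many values, so the traces are constant on each component. Hence $\mathcal M$ is finite, and the traces of $V$ are algebraic integers.

Now give $V$ its regular singular algebraic structure and its canonical metric. By Lemma \ref{regular}, $\theta$ is nilpotent. For $|s|=1$, let $V_s$ be the local system obtained by replacing $\theta$ with $s\theta$ and keeping the metric. By Fact \ref{harmonic}(2), $V_s$ is semisimple and the metric is canonical for $V_s$ as well.

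By uniqueness of the metric, the isomorphism $p_1^*V\cong p_2^*V$ on $Z_g$ can be chosen to be an isometry. It then identifies the two harmonic bundles, and hence the two pullbacks of $V_s$. So $s\mapsto V_s$ is a continuous map from the circle to the finite set $\mathcal M$, and $V_s\cong V$. This isomorphism can again be chosen to be an isometry. Fact \ref{harmonic}(3) completes the proof.
\end{proof}

\begin{prop}\label{vhs}
Suppose that some $G$-invariant connection $V$ is not trivial over $E$. After refining $U$ and passing to a subgroup of finite index in $G$, there is a $G$-invariant local system $\h$ of $\Q$-simple Lie algebras on $U$ such that:
\begin{enumerate}
\item its monodromy preserves a lattice and is Zariski dense in the adjoint group $H$ of a fiber;
\item it carries a polarized variation of Hodge structure of weight zero for which the bracket is a morphism, and the Hodge decomposition with this property is unique, on $U$ and on every finer model.
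\end{enumerate}
\end{prop}
\begin{proof}
The semisimplification $V^{ss}$ is $G$-invariant, and is regular by Lemma \ref{regular}. We claim that its monodromy is infinite. Otherwise, over $E$, the connection $V$ is an iterated extension of trivial connections. Let $V_1$ be the largest trivial subconnection of $V$, and let $V_2/V_1$ be that of $V/V_1$. The extension $V_2$ does not split, and is given by a nonzero matrix of classes in $H^1(E,\C)$. The span of these classes depends only on the isomorphism class of $V$, so it is $G$-stable. This contradicts Proposition \ref{forms}.

By Proposition \ref{rigid}, the monodromy of $V^{ss}$ is defined over a number field. Restriction of scalars gives a semisimple rational local system $\mathbb V$ with integral traces, which therefore preserves a lattice. It is $G$-invariant, because invariance of a semisimple local system is an identity between characters.

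Refine $U$ so that the Zariski closure $H_1$ of the monodromy of $\mathbb V$ is connected. It is reductive, and its Lie algebra is a canonical local subsystem of $\operatorname{End}\mathbb V$. After shrinking $G$, the irreducible constituents of $\mathbb V_\C$ are $G$-invariant, as are the rational and complex simple ideals of this Lie algebra.

If $H_1$ were a torus, the constituents of $\mathbb V_\C$ would be polarized variations of rank one, hence unitary. The monodromy would be bounded and discrete, hence finite. So $H_1$ is not a torus, and we take for $\h$ a $\Q$-simple ideal of its Lie algebra. This gives (1).

The simple ideals $\h_j$ of $\h_\C$ are irreducible and pairwise nonisomorphic local systems. By Proposition \ref{rigid}, each underlies a polarized complex variation. Its grading is unique up to a shift \cite[Proposition 1.13]{Del87}. The flat maps $\Lambda^2\h_j\to\h_j$ form a line spanned by the bracket. By the theorem of the fixed part the bracket is homogeneous, and exactly one shift gives it degree zero.

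The polarization and the Killing form identify $\h_j$ with its complex conjugate, so the ideal $\h_j$ is real. By uniqueness, conjugation reverses its grading. By irreducibility, the polarization is a multiple of the Hermitian form defined by the Killing form. Summing over $j$ gives (2). The uniqueness argument applies on any finer model, since the monodromy remains Zariski dense there.
\end{proof}

\section{The period map}

Let $\h$ and $H$ be as in Proposition \ref{vhs}. Refining $U$, we may assume that the monodromy group $\Gamma_0$ lies in a neat congruence subgroup $\Gamma\subseteq H(\Q)^+$. Trivialize $\h$ on the universal cover $\widetilde U$, with fiber $\h_0$. The Hodge filtration gives a $\Gamma_0$-equivariant period map
\[
\varphi:\widetilde U\to\mathcal D\subseteq\check{\mathcal D},
\]
where $\mathcal D$ is an open $H(\R)^+$-orbit in a flag variety $\check{\mathcal D}$ of $H_\C$. We do not yet know that $\mathcal D$ is a symmetric domain.

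Let $g\in G$. On a suitable graph $Z$ there is an isomorphism $p_1^*\h\cong p_2^*\h$ of local systems of Lie algebras. It is unique, because an automorphism of $\h_0$ commuting with a Zariski dense subgroup of $H$ is trivial. Choose lifts $\tilde p_1,\tilde p_2:\widetilde Z\to\widetilde U$. The isomorphism becomes an element $\lambda_g\in\operatorname{Aut}(\h_0)$, and uniqueness of the Hodge decomposition gives
\begin{equation}\label{hecke}
\varphi\circ\tilde p_2=\lambda_g\cdot(\varphi\circ\tilde p_1).
\end{equation}
The class of $\lambda_g$ in the finite group $\operatorname{Aut}(\h_0\otimes\R)/H(\R)^+$ depends only on $g$ and is compatible with composition. Shrinking $G$, we may assume that $\lambda_g\in H(\Q)^+$ for all $g\in G$.

Let $P\to U$ be the algebraic principal $H$-bundle with regular flat connection attached to $\h$, and let $W$ be a smooth $H_\C$-variety. An algebraic section of $P\times_HW$ gives a $\Gamma_0$-equivariant holomorphic map $f:\widetilde U\to W$. We call such a map \emph{admissible} if it satisfies \eqref{hecke}, with $f$ in place of $\varphi$, for all $g\in G$.

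\begin{lemma}\label{homogeneous}
If $f$ is admissible, there is an $H(\C)$-orbit $O\subseteq W$ such that $f$ is a submersion into $O$ at a general point.
\end{lemma}
\begin{proof}
Shrink $U$ so that $f$ has constant rank $r$. Let $W_l$ be the variety of $l$-jets of $r$-dimensional submanifolds of $W$. Let $f_l:\widetilde U\to W_l$ assign to $u$ the $l$-jet of the local image of $f$. Since the connection is algebraic, $f_l$ is admissible.

Let $W_l'$ be the Zariski closure of $H(\C)\cdot f_l(\widetilde U)$, which is irreducible. If $\beta$ is an $H$-invariant rational function on $W_l'$, then $\beta\circ f_l$ is a rational function on $U$. It is fixed by $G$ because of \eqref{hecke}, so it is constant by Lemma \ref{functions}. Hence $\beta$ is constant. By Rosenlicht's theorem, $W_l'$ has a dense open orbit.

Choose $u\in\widetilde U$ such that $f_l(u)$ lies in this orbit for every $l$. Put $y=f(u)$, let $Y$ be the germ of the image of $f$ at $y$, and let $v\in T_yY$. The derivative of $f_l$ in a direction over $v$ is tangent to the orbit. So it is induced by some $\xi\in\h_0\otimes\C$. In coordinates in which $Y$ is a coordinate plane, this says that $\xi(y)=v$ and that the normal component of $\xi|_Y$ has zero $l$-jet at $y$. As $l$ grows, these $\xi$ form a decreasing sequence of nonempty affine subspaces of a finite dimensional space. Hence some $\xi$ with $\xi(y)=v$ is tangent to $Y$.

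Let $\mathfrak n\subseteq\h_0\otimes\C$ be the subspace of elements tangent to $Y$. By analytic continuation they are tangent to the local image of $f$ at every point of $\widetilde U$. So $\mathfrak n$ is $\Gamma_0$-stable, and is an ideal by Zariski density. Let $N$ be the corresponding normal subgroup. We have shown that $Y$ is open in $Ny$. The Zariski closure of $Ny$ is therefore that of $f(\widetilde U)$. It is stable under $\Gamma_0$, hence under $H$. So $Y$ is open in $H(\C)y$.
\end{proof}

The next theorem makes no assumption on the Galois groupoid.

\begin{thm}\label{core}
Let $p$ be a geometrically trivial minimal type that is not $\omega$-categorical. Suppose that a subgroup of finite index in $\GG$ has an invariant connection $V$ that is not trivial over $E$. Then $a$ is interalgebraic with a point $m$ such that $\t p(m/K)$ is a Shimura type. Moreover:
\begin{enumerate}
\item a subgroup of finite index in $\GG$ acts on $m$ by Hecke correspondences;
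\item if $V$ is pulled back along a dominant map $U\to U_0$, then $m$ is algebraic over $K(U_0)$.
\end{enumerate}
\end{thm}
\begin{proof}
The Hodge filtration is algebraic \cite{Sch}, so $\varphi$ is admissible. By Lemma \ref{homogeneous} it is generically a submersion. Griffiths transversality then gives $\h_\C=F^{-1}$. So the only Hodge types are $(-1,1)$, $(0,0)$ and $(1,-1)$, and $\mathcal D$ is the Hermitian symmetric domain of $H(\R)^+$. It has positive dimension, since $\Gamma_0$ is infinite and discrete.

By Borel's theorem \cite{Bor}, $\varphi$ descends to a dominant algebraic map $U\to M=\Gamma\backslash\mathcal D$. This is a point $m\in M(E)$ outside $M(K)$, so $m$ is interalgebraic with $a$. Equation \eqref{hecke} says that $(m,gm)$ lies on the Hecke correspondence of $\lambda_g$, which proves (1).

Fix $k$. After refining $U$, the point $j_k(m)\in J_k(M)(E)$ is a morphism $U\to J_k(M)$. It lifts to a map $f:\widetilde U\to J_k(\mathcal D)$ over $\varphi$, given by an algebraic section of $P\times_HJ_k(\check{\mathcal D})$. Elements of $G$ commute with $\partial$, so $g(j_k(m))=j_k(gm)$. Hecke correspondences are defined over the constants, so $(j_k(m),j_k(gm))$ is a $k$-jet of the correspondence of $\lambda_g$. Thus $f$ is admissible. By Lemma \ref{homogeneous}, the morphism $U\to J_k(M)$ dominates $Q_O$ for some orbit $O$. Hence $\tp(m/K)$ is a Shimura type.

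In case (2), $V$ is trivial on the fibers of $U\to U_0$. So are $V^{ss}$ and the local systems $\mathbb V$ and $\h$ built from it. By the theorem of the fixed part, the map $U\to M$ is constant on each component of a general fiber.
\end{proof}

\section{Equations with a finite dimensional Galois groupoid}

We can now prove the theorem stated in the introduction.

\begin{thm}\label{main}
Let $p$ be a geometrically trivial minimal type whose Galois groupoid is finite dimensional. Then $p$ is not $\omega$-categorical if and only if it is interalgebraic with a Shimura type.
\end{thm}

\subsection{The general case}
We first recall the construction of the Lie algebra of the Galois groupoid \cite{Mal}. Let $J$ be the $E$-vector space of infinite jets of vector fields. In coordinates, an element of $J$ is a family $j=(\xi_{i,\beta})$ of elements of $E$, with $\beta\in\mathbb N^n$, standing for the partial derivatives of a vector field $\sum\xi_i\,\partial/\partial x_i$. The space $J$ has the flat Spencer connection
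\[
(\nabla_lj)_{i,\beta}=\frac{\partial\xi_{i,\beta}}{\partial x_l}-\xi_{i,\beta+1_l},
\]
where $1_l$ is the $l$-th unit vector. Its horizontal elements are the jets of the elements of $T$.

Each $j\in J$ defines a $K$-derivation $\hat\jmath$ of $\E$. To obtain $\hat\jmath(x_i^\alpha)$, expand $D^\alpha(\xi_i(x))$ by the chain rule and substitute the $\xi_{i,\beta}$ for the partial derivatives of $\xi_i$. The chain rule also gives
\begin{equation}\label{spencer}
[D_s,\hat\jmath\,]=\sum_l(D_sx_l)\,\widehat{\nabla_lj}.
\end{equation}
Put $\g=\{j\in J:\hat\jmath(\I)=0\}$.

\begin{lemma}\label{liealgebra}
If the Galois groupoid has finite dimension $d$, then $\g$ is a $\GG$-invariant connection of rank $d$, and the projection $\g\to T$ is onto.
\end{lemma}
\begin{proof}
The field $\I$ is stable under the $D_s$, and the matrix $(D_sx_l)$ is invertible. So \eqref{spencer} shows that $\g$ is stable under $\nabla$. The construction is intrinsic, so $\GG$ acts on $\g$ preserving $\nabla$.

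If we allow the $\xi_{i,\beta}$ to lie in $\E$, we obtain every $K$-derivation of $\E$ exactly once, because the chain rule formulas are triangular. Formal changes of the $n$ source variables, with rational coefficients, act on $\E$ with fixed field $E$. They commute with $\partial$ and with $\hat\jmath$ for $j\in J$. They therefore preserve the $d$-dimensional space $\Der(\E/K\I)$, acting separately on each coordinate $\xi_{i,\beta}$. The reduced echelon basis of this space is fixed, so it has coordinates in $E$. Thus $\g\otimes_E\E=\Der(\E/K\I)$.

Finally, $E$ and $\I$ are linearly disjoint over the constants of $E$, which lie in $K$. So $x_1,\dots,x_n$ are algebraically independent over $K\I$, and $\g\to T$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
One direction is Lemma \ref{converse}. Suppose that $p$ is not $\omega$-categorical. By Theorem \ref{core} and Lemma \ref{liealgebra}, it suffices to show that $\g$ is not trivial over $E$.

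Assume that it is. Its horizontal elements then form a finite dimensional $\GG$-stable $K$-space $\mathfrak a\subseteq T$ that spans $T$ over $E$. This space consists of all $\xi\in T$ whose extension to $\E$ kills $\I$. It is therefore stable under $[\partial,\cdot\,]$. Since $K$ is differentially closed, $\mathfrak a$ has a basis commuting with $\partial$.

Let $\xi$ be in this basis and let $\eta\in\mathfrak a$. The vector $c_\xi$ of \eqref{cxi} has entries in $\I$, so
\[
0=\eta(c_\xi)=e^{-1}[\eta,\xi](x).
\]
Hence $\mathfrak a$ is abelian. Choose $\xi_1,\dots,\xi_n\in\mathfrak a$ forming an $E$-basis of $T$. If $\sum f_i\xi_i$ commutes with every $\xi_l$, then all $f_i$ lie in $K$. So the $\xi_i$ are a $K$-basis of $\mathfrak a$. Because they commute, the dual $1$-forms are closed. These forms span a nonzero finite dimensional $\GG$-stable space, contradicting Proposition \ref{forms}.
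\end{proof}

\subsection{Equations of order at most three}

\begin{cor}
Let $p$ be as in Theorem \ref{main}. If $p$ has order at most two, it is $\omega$-categorical. If $p$ has order three, it is not $\omega$-categorical if and only if it is interalgebraic with the generic type of \eqref{curve} for an arithmetic Fuchsian group $\Gamma$ and some $\kappa\in K$.
\end{cor}
\begin{proof}
It suffices to show that a trivial Shimura type on $M$ has order at least $\dim M+2$. Triviality gives $m'\neq0$, so the jets in $O_2$ have nonzero velocity.

Fix a point of $\check{\mathcal D}$, with associated grading $\mathfrak p^-\oplus\mathfrak k\oplus\mathfrak p^+$ of the Lie algebra, and use $\mathfrak p^-$ as a chart at that point. Consider a $2$-jet there with velocity $v\neq0$. The grading element rescales $v$. An element $u\in\mathfrak p^+$ fixes $v$ and changes the acceleration by $\pm[v,[v,u]]$. This is nonzero when $u$ and $v$ belong to an $\mathfrak{sl}_2$-triple. So $\dim O_2\geq\dim M+2$.
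\end{proof}

\subsection{The Schwarzian equations}
Let $R\in\C(y)$, and suppose that $\frac{du}{dy}+u^2+\frac12R=0$ has no algebraic solution. Then \eqref{schwarzian} is strongly minimal and geometrically trivial \cite{CFN,BCFN1}. Write $S_y$ for the Schwarzian derivative with respect to $y$.

\begin{thm}\label{schw}
Equation \eqref{schwarzian} is not $\omega$-categorical if and only if
\[
R=S_y(f)+R_\Gamma(f)f_y^2
\]
for an arithmetic Fuchsian group $\Gamma$ and a nonconstant $f\in\C(y)^{alg}$.
\end{thm}
\begin{proof}
Take for $K$ a differential closure of $\C(t)$, and let $y$ be a generic solution over $K$. If $R$ has the stated form, then $f(y)$ is a generic solution of \eqref{curve} with $\kappa=0$. After replacing $\Gamma$ by a commensurable neat congruence group, Lemma \ref{converse} applies.

Conversely, suppose that the equation is not $\omega$-categorical. It is invariant under M\"obius changes of $t$. So for $c\in\{1,t,t^2\}$ there is $\xi_c\in T$ commuting with $\partial$ and satisfying $\xi_c(y)=cy'$. The determinant of these three derivations on $(y,y',y'')$ is $2y'^3$. By Lemmas \ref{lie} and \ref{liealgebra}, $\g$ has rank three. By \eqref{cxi}, its local horizontal sections commute with the $\xi_c$. The local vector fields commuting with the $\xi_c$ form a space of dimension at most three, so they are exactly these sections.

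For a local function $\phi(y)$, consider the vector field
\[
\phi\,\frac{\partial}{\partial y}+\phi_yy'\,\frac{\partial}{\partial y'}+(\phi_{yy}y'^2+\phi_yy'')\,\frac{\partial}{\partial y''}.
\]
A direct computation shows that it commutes with the $\xi_c$ if and only if
\[
\phi_{yyy}+2R\phi_y+R_y\phi=0.
\]
So $\g$ is the connection of this linear equation, and is pulled back from the $y$-line. It is not trivial over $E$, by the proof of Theorem \ref{main}. Theorem \ref{core}(2) now shows that $m$ is algebraic over $K(y)$. Hence $M$ is a curve, and there is $x=f\in K(y)^{alg}\setminus K$ satisfying \eqref{curve}.

Let $\delta$ be the derivation of $K(y)^{alg}$ that extends $\partial|_K$ and kills $y$, so that $x'=\delta f+f_yy'$. Eliminate $y'''$ using \eqref{schwarzian}. The left side of \eqref{curve} becomes a polynomial in $y''$, in which the coefficient of $y''^2$ is
\[
\frac32\Big(\frac{f_y}{y'x'}-\frac{f_y^2}{x'^2}\Big)=\frac32\,\frac{f_y\,\delta f}{y'x'^2}.
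\]
Since $y,y',y''$ are algebraically independent over $K$, we get $\delta f=0$. Thus $f\in\C(y)^{alg}$. The chain rule for the Schwarzian derivative then turns \eqref{curve} into
\[
\big(S_y(f)+R_\Gamma(f)f_y^2-R\big)\,y'^2=\kappa .
\]
As $y'$ is transcendental over $K(y)$, the factor in parentheses vanishes.
\end{proof}

An algebraic pullback of a uniformizing equation has regular singularities and rational exponent differences. So, under the hypothesis of Theorem \ref{schw}, equation \eqref{schwarzian} is $\omega$-categorical whenever $\psi_{yy}+\frac12R\psi=0$ has an irregular singular point or an irrational exponent difference.

\end{document}
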